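\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[textwidth=14cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dmu}{\,\mathrm{d}\mu}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[A short proof of Carleson's theorem]{A short proof of Carleson's
theorem and of its metric space version}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the metric space Carleson theorem of Becker, van
Doorn, Jamneshan, Srivastava and Thiele, and with it of the almost everywhere
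convergence of Fourier series. The proof consists of a greedy selection of
large local Fourier coefficients, an exponential estimate for one fixed
frequency, and a union bound. It uses no dyadic grids, no densities, and no
orthogonality between trees. It gives a wider range of exponents and a smaller
constant, under fewer axioms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The partial Fourier sums of a $2\pi$-periodic locally integrable function $f$
are
\[
  S_Nf(x):=\sum_{n=-N}^N\widehat f_ne^{inx},\qquad
  \widehat f_n:=\frac1{2\pi}\int_0^{2\pi}f(y)e^{-iny}\,\mathrm{d}y .
\]
Kolmogorov showed that they may diverge almost everywhere. Luzin's conjecture
that this cannot happen for square integrable $f$ was proved by Carleson
\cite{Car}, and Hunt \cite{Hunt} extended the result to all exponents $p>1$.

\begin{theorem}[classical Carleson]\label{classical}
Let $f:\R\to\C$ be $2\pi$-periodic. Assume that $f$ is continuous, or more
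generally that $f\in L^p(0,2\pi)$ for some $1<p<\infty$. Then
$S_Nf(x)\to f(x)$ for almost every $x\in\R$.
\end{theorem}

Further proofs are due to Fefferman \cite{Fef} and to Lacey and Thiele
\cite{LT}, the latter being commonly regarded as the simplest. Lie \cite{Lie}
and Zorin-Kranich \cite{ZK} extended Fefferman's method to polynomial phases.
Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST} carried it to
an axiomatic setting on doubling metric measure spaces, with a proof of some
forty pages. The blueprint \cite{Blue} expands that proof, deduces
Theorem~\ref{classical} for continuous functions, and underlies the
formalization described in \cite{Lean}. Convergence for functions in $L\log L$
is the subject of the recent preprint \cite{OAI}; we do not address this
endpoint.

In this paper we reprove the three main theorems of \cite{Blue}, namely the
classical, the metric space and the linearised Carleson theorem, without using
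any of its lemmas. The arguments of \cite{Fef,LT,Blue} all sort tiles by a
density attached to the linearizing function, and all have to show that
different trees are almost orthogonal. In addition, \cite{LT} passes to an
average of wave packet models, while \cite{Blue} constructs dyadic structures
in space and in frequency. None of these steps occurs below. The only
orthogonality we need is that between two modulated bump functions. Apart from
basic measure theory and topology, we quote only the $L^2$ bounds for the
Hardy--Littlewood maximal function and the maximal Hilbert transform, and these
only to check the hypotheses on the real line.

The overall strategy is Carleson's own: sort local Fourier coefficients by
their size, and estimate pointwise outside an exceptional set. Demeter
\cite[Section~4]{Dem} presents it for Walsh series, including the observation
that at each point only one tree of each size contributes, and traces a Fourier
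version to \cite{DLTT}. The closest work is Di Plinio's recent paper \cite{DiP}
on functions with values in UMD spaces. It combines a packing estimate for
single tiles with an exponential estimate for trees, using band-limited model
sums and phase-space projections on the real line.

Our contribution is a way of carrying out this strategy with very little
machinery. We define a local coefficient by testing against \emph{all} H\"older
bumps on a ball. A single scale of the singular integral is then controlled by
one coefficient, and a tree is estimated by cutting its kernel into bumps.
Moreover, we let the selected frequencies be polynomially far apart. This makes
their orthogonality immediate and costs only logarithmically many scales.

The individual devices are known. The selection by size is modelled on
\cite{LT}, and its proof is a large values argument of Hal\'asz--Montgomery
type. Discarding the points covered by too many selected balls goes back to
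\cite{Fef}. The passage from Lipschitz to H\"older bumps in
Lemma~\ref{holder} follows \cite{ZK,Blue}. Section~\ref{sec-tree} uses a
Whitney decomposition and the iteration of John and Nirenberg \cite{JN}.

\subsection{Statement of the metric space Carleson theorems}

The setting is that of \cite{Blue}, with some axioms left out. Fix an integer
$a\ge4$. Let $(X,\rho)$ be a complete, locally compact metric space, and let
$\mu$ be a non-zero, locally finite Borel measure on $X$ with
\begin{equation}\label{doubling}
  \mu(2B)\le2^a\mu(B)
\end{equation}
for all balls $B$. Here balls $B=B(x,R)$ are open and come with a center and a
radius, and $tB:=B(x,tR)$. It follows that balls have positive finite measure
and compact closure.

Let $\Theta$ be a family of continuous functions $X\to\R$, equipped with a
metric $d_B$ for each ball $B$, and write $e(r):=e^{ir}$. For all
$\vartheta,\theta\in\Theta$ and all balls $B$ we assume
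\begin{gather}
  |(\vartheta-\theta)(x)-(\vartheta-\theta)(y)|\le d_B(\vartheta,\theta)
  \qquad(x,y\in B),\label{osc}\\
  d_B\le d_{tB}\quad(t\ge1),\qquad\qquad 2d_B\le d_{2^aB},\label{growth}\\
  \Big|\int e(\vartheta-\theta)\varphi\dmu\Big|
  \le2^a\mu(B)\|\varphi\|_{\Lip(B)}(1+d_B(\vartheta,\theta))^{-1/a}.
  \label{cancel}
\end{gather}
In \eqref{cancel}, $\varphi$ is any Lipschitz function on $X$ supported in $B$,
and $\|\varphi\|_{\Lip(B)}$ is $\sup_B|\varphi|$ plus the radius of $B$ times
the Lipschitz constant of $\varphi$ on $B$. Every cancellative compatible
collection in the sense of \cite{Blue} has these properties.

Put $V(x,y):=\mu(B(x,\rho(x,y)))$. Let $K:X\times X\to\C$ be a one-sided
Calder\'on--Zygmund kernel, meaning that $K$ is measurable and that
\begin{equation}\label{kernel}
  |K(x,y)|\le\frac{2^{a^3}}{V(x,y)},\qquad
  |K(x,y)-K(x,y')|\le\Big(\frac{\rho(y,y')}{\rho(x,y)}\Big)^{1/a}
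  \frac{2^{a^3}}{V(x,y)}
\end{equation}
whenever $x\ne y$ and $2\rho(y,y')\le\rho(x,y)$. We abbreviate
\[
  f_\theta:=f\,e(\theta),\qquad
  K_{R_1,R_2}g(x):=\int_{R_1<\rho(x,y)<R_2}K(x,y)g(y)\dmu(y).
\]
The generalized Carleson operator and the non-tangential maximal operator are
\begin{align*}
  Tf(x)&:=\sup_{\theta\in\Theta}\ \sup_{0<R_1<R_2}|K_{R_1,R_2}f_\theta(x)|,\\
  T_*g(x)&:=\sup_{0<R_1<R_2}\ \sup_{\rho(x,x')<R_1}|K_{R_1,R_2}g(x')|.
\end{align*}

\begin{theorem}[metric space Carleson]\label{metric}
Assume that $\|T_*g\|_2\le2^{a^3}\|g\|_2$ for all bounded measurable $g$
supported on a set of finite measure. Let $1<q<\infty$, let $F,G\subset X$ be
Borel sets, and let $f$ be a Borel function with $|f|\le\one_F$. Then
\begin{equation}\label{main}
  \int_GTf\dmu\le2^{a^3+22a}\frac{q^3}{(q-1)^2}\,
  \mu(G)^{1-\frac1q}\mu(F)^{\frac1q}.
\end{equation}
\end{theorem}

For a Borel function $Q:X\to\Theta$ with finite range, put
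\begin{align*}
  T_Qf(x)&:=\sup_{0<R_1<R_2}|K_{R_1,R_2}f_{Q(x)}(x)|,\\
  R_Q(\theta,x)&:=\sup\{r>0:d_{B(x,r)}(\theta,Q(x))<1\},\\
  T_Q^\theta g(x)&:=\sup_{0<R_1<R_2}\ \sup_{\rho(x,x')<R_1}
  |K_{R_1,\min\{R_2,R_Q(\theta,x')\}}\,g(x')|.
\end{align*}

\begin{theorem}[linearised metric Carleson]\label{linearised}
Let $Q$ be as above, and assume that
\begin{equation}\label{hyp}
  \|T_Q^\theta g\|_2\le2^{a^3}\|g\|_2
\end{equation}
for all $\theta\in\Theta$ and all bounded measurable $g$ supported on a set of
finite measure. Then \eqref{main} holds with $T_Q$ in place of $T$, for all
$q,F,G,f$ as in Theorem~\ref{metric}.
\end{theorem}

\begin{remark}
The theorems in \cite{Blue} are stated for $1<q\le2$ with the constant
$2^{443a^3}(q-1)^{-6}$. In this range the constant in \eqref{main} is at most
$2^{3a^3}(q-1)^{-2}$. Two axioms of \cite{Blue} are not needed here: the upper
bound for $d_{2B}$ in terms of $d_B$, and the doubling property of the metric
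spaces $(\Theta,d_B)$. The present proof has not been formalized.
\end{remark}

\section{Proof of Metric Space Carleson, overview}\label{sec-overview}

We state three propositions. Section~\ref{sec-metric} deduces
Theorems~\ref{metric} and~\ref{linearised} from the first of them, and
Section~\ref{sec-finitary} deduces the first from the other two. These are
proved in Sections~\ref{sec-select} and~\ref{sec-tree}. Each of these four
sections depends only on the present one. Theorem~\ref{classical} is derived in
Section~\ref{sec-classical}.

Assume the hypotheses of Theorem~\ref{linearised}. We divide $K$ by $2^{a^3}$,
so that the factor $2^{a^3}$ in \eqref{kernel} and \eqref{hyp} becomes $1$. Put
\[
  A:=2^a,\qquad\tau:=1/a,
\]
and note that $A\ge4a\ge16$. The powers of $A$ below matter only for the value
of the constant in \eqref{main}. For sets not known to be measurable, $\mu$
denotes outer measure.

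Fix an integer $S\ge5$, a bounded Borel set $F$, and a Borel function $f$ with
$|f|\le\one_F$. A \emph{scale} is an integer in $[-S,S]$, and an
\emph{interval} is a non-empty set of consecutive scales. We call
$B_{x,s}:=B(x,2^s)$ a ball of scale $s$, and we write $d_{x,s}:=d_{B_{x,s}}$.
Define
\[
  M(x):=\max_{|s|\le S}\frac{\mu(F\cap B_{x,s})}{\mu(B_{x,s})}\le1 .
\]

Let $\chi(r):=\min\{1,\max\{0,2-2r\}\}$ and
$\psi_s(r):=\chi(2^{2-s}r)-\chi(2^{3-s}r)$. The function $\psi_s$ takes values
in $[0,1]$, vanishes outside $(2^{s-4},2^{s-2})$, and has Lipschitz constant
$2^{4-s}$. Moreover $\sum_{s\in\Z}\psi_s=1$ on $(0,\infty)$. For a set $J$ of
scales put
\[
  K_s(x,y):=K(x,y)\psi_s(\rho(x,y)),\qquad
  H_Jg(x):=\sum_{s\in J}\int K_s(x,y)g(y)\dmu(y).
\]

\begin{proposition}[finitary Carleson]\label{finitary}
Let $l,m\ge0$ be integers. There is a set $E$ with $\mu(E)\le2^{-m}\mu(F)$ such
that for all $x\notin E$ with $M(x)\le2^{-l}$ and all intervals $J$,
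\[
  |H_Jf_{Q(x)}(x)|\le4A^{19}(1+l+m)2^{-l}.
\]
\end{proposition}

To state the other two propositions, define for $\varphi:X\to\C$
\[
  \|\varphi\|_s:=\sup_X|\varphi|+
  \sup_{y\ne y'}\frac{|\varphi(y)-\varphi(y')|}{(2^{-s}\rho(y,y'))^\tau}.
\]
This norm is submultiplicative, and it is non-decreasing in $s$. For $x\in X$,
a scale $s$ and $\theta\in Q(X)$, the \emph{local coefficient} of $f$ is
\[
  c(x,s,\theta):=\sup\Big\{\frac1{\mu(B_{x,s})}
  \Big|\int f_\theta\,\varphi\dmu\Big|\ :\
  \|\varphi\|_s\le1,\ \varphi=0\text{ outside }B_{x,s}\Big\}.
\]
Clearly $c(x,s,\theta)\le M(x)$.

\begin{proposition}[top selection]\label{select}
Let $\lambda>0$, $N\ge1$ and $L:=(2A^3N)^{2a^2}$. There is a finite list of
balls $B_j$ of scales $s_j$ and of frequencies $\theta_j\in Q(X)$ with
\begin{equation}\label{count}
  \sum_j\mu(B_j)\le2\lambda^{-2}\mu(F)
\end{equation}
such that whenever $c(x,s,\theta)>\lambda$, one of the following holds:
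\begin{enumerate}
\item[(i)] for some $j$ we have $x\in2B_j$, $s\le s_j$ and
$d_{x,s}(\theta,\theta_j)\le L$;
\item[(ii)] $x\in2B_j$ for more than $N$ indices $j$.
\end{enumerate}
\end{proposition}

Let $B$ be a ball of scale $b$, let $\theta\in Q(X)$ and let $\lambda>0$. The
\emph{tree} $\fT(B,\theta,\lambda)$ is the set of all pairs $(x,J)$ of a point
$x\in2B$ and an interval $J$ with $\max J\le b$ such that
\begin{equation}\label{tree}
  d_{x,\max J}(Q(x),\theta)<1,\qquad
  c(x,s,\theta)\le\lambda\ \text{ for all scales }s\ge\min J .
\end{equation}
By \eqref{growth}, these conditions pass to subintervals of $J$.

\begin{proposition}[tree operator]\label{treeprop}
For an integer $n\ge0$, let $E_n(B,\theta,\lambda)$ be the set of all $x$ such
that $|H_Jf_\theta(x)|>nA^{18}\lambda$ for some $J$ with
$(x,J)\in\fT(B,\theta,\lambda)$. Then
\[
  \mu(E_n(B,\theta,\lambda))\le2^{-n}A\,\mu(B).
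\]
\end{proposition}

The two propositions fit together as follows. At a point $x$, we group the
scales according to the size of the coefficients near the frequency $Q(x)$. Up
to $O(k)$ scales, the group of size $2^{-k}$ lies in the tree of a single
selected top. These tops have total measure $O(2^{2k})\mu(F)$, so with $n$ about
$3k$ we can afford to remove all of their exceptional sets. The group then
contributes $O(k2^{-k})$, which is summable.

\subsection{Auxiliary lemmas}

\begin{lemma}[greedy cover]\label{greedy}
Consider a family of balls with centers in a bounded set and radii in a finite
set. It has a finite disjoint subfamily such that the center of each ball $B$
of the family lies in $2B'$ for a ball $B'$ of the subfamily whose radius is at
least that of $B$.
\end{lemma}

\begin{proof}
Keep choosing a ball of largest radius among those disjoint from all earlier
choices. This stops, because the balls lie in a set of finite measure and their
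measures are bounded below by \eqref{doubling}. Given $B$, let $B'$ be the
first chosen ball that meets it.
\end{proof}

\begin{lemma}[kernel bump]\label{bump}
The function $K_s(x,\cdot)$ vanishes outside $B(x,2^{s-2})$ and satisfies
$\|K_s(x,\cdot)\|_s\le A^5/\mu(B_{x,s})$. In particular, for scales $s$ and
$\theta\in Q(X)$,
\begin{equation}\label{single}
  |H_{\{s\}}f_\theta(x)|\le A^5c(x,s,\theta),\qquad
  \int|K_s(x,y)f(y)|\dmu(y)\le A^5M(x).
\end{equation}
\end{lemma}

\begin{proof}
Put $w:=A^4/\mu(B_{x,s})$. If $K_s(x,y)\ne0$, then
$2^{s-4}<\rho(x,y)<2^{s-2}$, and hence $1/V(x,y)\le w$. Thus
$|K_s(x,\cdot)|\le w$. To estimate $|K_s(x,y)-K_s(x,y')|$, we may assume
$K_s(x,y)\ne0$. Let $\delta:=2^{-s}\rho(y,y')$. If $\delta>1/32$, the
difference is at most $2w\le5w\delta^\tau$. Otherwise
$2\rho(y,y')\le\rho(x,y)$, and the Lipschitz bound for $\psi_s$ together with
\eqref{kernel} gives the bound $16\delta w+(16\delta)^\tau w\le4w\delta^\tau$.
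So the norm is at most $6w$.
\end{proof}

\section{Proof of Metric Space Carleson}\label{sec-metric}

All suprema over radii below can be restricted to rational radii, by dominated
convergence, and so they define measurable functions.

\begin{proof}[Proof of Theorem~\ref{linearised}]
We may assume $0<\mu(F)<\infty$. We first show the distributional inequality of
Hunt's type
\begin{equation}\label{distribution}
  \mu\big(\{T_Qf>A^{20}(1+|j|)\min\{1,2^{-j}\}\}\big)\le2^{j+1}A\,\mu(F)
  \qquad(j\in\Z).
\end{equation}
Define $T_{Q,S}$ like $T_Q$, but with $2^{-S}\le R_1<R_2\le2^{S-4}$. For any
point $o\in X$ we have
$T_Qf\le\liminf_{S\to\infty}T_{Q,S}(f\one_{B(o,S)})$. By Fatou's lemma it
suffices to prove \eqref{distribution} for $T_{Q,S}$ and bounded $F$, which is
the situation of Section~\ref{sec-overview}.

Given such $R_1,R_2$, every $s$ for which $(2^{s-4},2^{s-2})$ meets $(R_1,R_2)$
is a scale. Those with $(2^{s-4},2^{s-2})\subset(R_1,R_2)$ are consecutive, and
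there are at most four others. By \eqref{single},
\[
  T_{Q,S}f(x)\le\max_J|H_Jf_{Q(x)}(x)|+4A^5M(x),
\]
where $J$ runs over all intervals. Proposition~\ref{finitary} therefore gives
\[
  \mu\big(\{T_{Q,S}f>A^{20}(1+l+m)2^{-l}\}\big)
  \le2^{-m}\mu(F)+\mu(\{M>2^{-l}\}).
\]
The set $\{M>2^{-l}\}$ is empty for $l=0$. In general it has measure at most
$2^lA\mu(F)$, by Lemma~\ref{greedy} applied to the balls $B_{x,s}$ in which $F$
has density greater than $2^{-l}$. Taking $(l,m)=(0,-j)$ for $j\le0$ and
$(l,m)=(j,0)$ for $j>0$ proves \eqref{distribution}.

Let $q':=q/(q-1)$. For $0<\varepsilon\le1$ we have
$1+|j|\le2\varepsilon^{-1}2^{\varepsilon|j|}$. Using this with
$\varepsilon=1/q'$ for $j\ge0$ and with $\varepsilon=1/q$ for $j<0$, we get
\[
  (1+|j|)\min\{1,2^{-j}\}\le2qq'2^{-j/q}.
\]
Given $t>0$, choose $j$ with $2^{j+1}A\mu(F)\le t<2^{j+2}A\mu(F)$. By
\eqref{distribution}, the decreasing rearrangement of $T_Qf$ satisfies
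$(T_Qf)^*(t)\le8qq'A^{21}(\mu(F)/t)^{1/q}$. Hence
\[
  \int_GT_Qf\dmu\le\int_0^{\mu(G)}(T_Qf)^*(t)\,\mathrm{d}t
  \le A^{22}q(q')^2\mu(G)^{1/q'}\mu(F)^{1/q}.
\]
Restoring the factor $2^{a^3}$ gives the constant in \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric}]
Since closed balls are compact, the continuous functions on $X$ form a
separable metrizable space under uniform convergence on balls. So $\Theta$
contains a dense sequence $\theta_1,\theta_2,\dots$, and the supremum defining
$Tf$ may be restricted to it. Let $Q_n(x)$ be the first of
$\theta_1,\dots,\theta_n$ that maximizes
$\sup_{R_1<R_2}|K_{R_1,R_2}f_\theta(x)|$. Then $T_{Q_n}f$ increases to $Tf$. As
$T_{Q_n}^\theta g\le T_*g$, Theorem~\ref{linearised} applies to each $Q_n$, and
we conclude by monotone convergence.
\end{proof}

\section{Proof of Finitary Carleson}\label{sec-finitary}

\begin{proof}[Proof of Proposition~\ref{finitary}]
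For each integer $k\ge0$ put $n_k:=3k+m+a+5$. Apply Proposition~\ref{select}
with $\lambda=2^{-k-1}$ and $N=2^{n_k}$, and call the resulting pairs
$(B_j,\theta_j)$ the tops of level $k$. Let $E^k$ be the union of the set of
points satisfying (ii) and of all the sets $E_{n_k}(B_j,\theta_j,2^{-k})$. By
Chebyshev's inequality, Proposition~\ref{treeprop} and \eqref{count},
\[
  \mu(E^k)\le2\cdot2^{-n_k}A\sum_j\mu(B_j)\le2^{-k-m-1}\mu(F).
\]
Thus $E:=\bigcup_kE^k$ has measure at most $2^{-m}\mu(F)$.

Fix $x\notin E$ with $M(x)\le2^{-l}$ and an interval $J$, and write
$\vartheta:=Q(x)$. Define the size of a scale $s$ by
\[
  \sigma(s):=\max\{c(x,s',\theta):\ s\le s'\le S,\ \theta\in Q(X),\
  d_{x,s}(\vartheta,\theta)<1\}.
\]
This is a non-increasing function of $s$ with
$c(x,s,\vartheta)\le\sigma(s)\le2^{-l}$. Scales of size zero contribute nothing
to $H_Jf_\vartheta(x)$, by \eqref{single}. The other scales in $J$ are
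partitioned into the sets
\[
  J_k:=\{s\in J:2^{-k-1}<\sigma(s)\le2^{-k}\},\qquad k\ge l,
\]
each of which is empty or an interval. We claim that
\begin{equation}\label{level}
  |H_{J_k}f_\vartheta(x)|\le2A^{18}n_k2^{-k}.
\end{equation}
This implies the proposition, because
\[
  \sum_{k\ge l}n_k2^{-k}=2^{1-l}(3l+m+a+8)\le2^{1-l}A(1+l+m).
\]

To prove \eqref{level}, assume $J_k\ne\emptyset$ and let $b:=\max J_k$. Since
$\sigma(b)>2^{-k-1}$, there are $s'\ge b$ and $\theta$ with
$c(x,s',\theta)>2^{-k-1}$ and $d_{x,b}(\vartheta,\theta)<1$. As $x\notin E^k$,
alternative (i) of Proposition~\ref{select} holds. So there is a top
$(B_j,\theta_j)$ of level $k$ with
\[
  x\in2B_j,\qquad b\le s_j,\qquad d_{x,b}(\vartheta,\theta_j)\le1+L\le2L,
\]
where $L=2^{2a^2(n_k+3a+1)}$. Define the integer $p$ by $2^p=2^{k+2}L$, and
note that $p+1\le9a^2n_k$. Let
\[
  J':=\{s\in J_k:s\le b-ap\}.
\]
By \eqref{growth}, lowering $s$ by $a$ at least halves $d_{x,s}$. Hence
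\begin{equation}\label{close}
  \max_{s\le b-ap}d_{x,s}(\vartheta,\theta_j)\le2^{-k-1}<1,\qquad
  \sum_{s\le b-ap}d_{x,s}(\vartheta,\theta_j)\le a2^{-k}.
\end{equation}

Suppose $J'\ne\emptyset$. By \eqref{close}, the frequency $\theta_j$ competes
in the definition of $\sigma(\min J')$. Thus $c(x,s,\theta_j)\le2^{-k}$ for all
scales $s\ge\min J'$, and so $(x,J')\in\fT(B_j,\theta_j,2^{-k})$. Since
$x\notin E^k$, we obtain
\[
  |H_{J'}f_{\theta_j}(x)|\le n_kA^{18}2^{-k},
\]
and this is trivially true if $J'$ is empty. Next let
$\omega:=e(\vartheta(x)-\theta_j(x))$. By \eqref{osc}, we have
$|e(\vartheta)-\omega e(\theta_j)|\le d_{x,s}(\vartheta,\theta_j)$ on
$B_{x,s}$. With \eqref{single} and \eqref{close} this gives
\[
  |H_{J'}f_\vartheta(x)-\omega H_{J'}f_{\theta_j}(x)|\le aA^52^{-k}.
\]
Finally, $J_k\setminus J'$ has at most $ap$ elements, and by \eqref{single}
each contributes at most $A^52^{-k}$. Since $a(p+1)\le9a^3n_k\le A^3n_k$, the
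three bounds add up to at most $(A^{18}+A^8)n_k2^{-k}$. This proves
\eqref{level}.
\end{proof}

\section{Proof of the Top Selection Proposition}\label{sec-select}

\begin{lemma}[H\"older cancellation]\label{holder}
Let $\varphi$ vanish outside $B=B_{x,s}$ and satisfy $\|\varphi\|_s\le1$. Then
\[
  \Big|\int e(\vartheta-\theta)\varphi\dmu\Big|
  \le A^3\mu(B)(1+d_B(\vartheta,\theta))^{-1/(2a^2)}.
\]
\end{lemma}

\begin{proof}
At the cost of a factor $4$, we may assume $\varphi\ge0$. Put
$t:=(1+d_B(\vartheta,\theta))^{-\tau/2}$ and
\[
  \tilde\varphi(y):=\inf_{z\in X}\Big(\varphi(z)+\frac{\rho(y,z)}{t2^s}\Big).
\]
Then $0\le\tilde\varphi\le\varphi$, so $\tilde\varphi$ vanishes outside $B$,
and $\|\tilde\varphi\|_{\Lip(2B)}\le3/t$. Distinguishing the cases
$\rho(y,z)\ge t2^s$ and $\rho(y,z)<t2^s$ shows that
$\varphi-\tilde\varphi\le t^\tau$. We apply \eqref{cancel} to $\tilde\varphi$
on the ball $2B$ and use $d_B\le d_{2B}$. This bounds the integral by
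$(t^\tau+3A^2t)\mu(B)\le4A^2t^\tau\mu(B)$. As $16\le A$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{select}]
Start with the empty list. As long as there is a triple $(x,s,\theta)$ with
$c(x,s,\theta)>\lambda$ for which both (i) and (ii) fail, choose such a triple
$(x_j,s_j,\theta_j)$ with $s_j$ maximal, and append $B_j:=B_{x_j,s_j}$ and
$\theta_j$ to the list. Conditions (i) and (ii) persist as the list grows, so
$s_1\ge s_2\ge\dots$. It suffices to prove \eqref{count} at each stage. Indeed,
the balls $B_j$ meet the bounded set $F$, so their measures are bounded below,
and then \eqref{count} forces the process to stop.

Choose $\varphi_j$ vanishing outside $B_j$ with $\|\varphi_j\|_{s_j}\le1$ and
$\int f_{\theta_j}\varphi_j\dmu>\lambda\mu(B_j)$. Suppose that $i<j$ and that
$B_i$ meets $B_j$. Then $x_j\in2B_i$. Since (ii) failed at step $j$, there are
at most $N$ such indices $i$ for each $j$. Since (i) failed, each of them
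satisfies $d_{B_j}(\theta_j,\theta_i)>L$. As
$\|\varphi_j\overline{\varphi_i}\|_{s_j}\le1$, Lemma~\ref{holder} and the
choice of $L$ give
\[
  \Big|\int e(\theta_j-\theta_i)\varphi_j\overline{\varphi_i}\dmu\Big|
  \le\frac{\mu(B_j)}{2N}.
\]
Expanding the square, we see that $g:=\sum_je(\theta_j)\varphi_j$ satisfies
$\|g\|_2^2\le2\sum_j\mu(B_j)$. Therefore
\[
  \lambda\sum_j\mu(B_j)\le\int fg\dmu
  \le\mu(F)^{1/2}\Big(2\sum_j\mu(B_j)\Big)^{1/2},
\]
which is \eqref{count}.
\end{proof}

\section{Proof of the Tree Operator Proposition}\label{sec-tree}

Fix $\theta$ and $\lambda$, and omit them from the notation $\fT(B)$ and
$E_n(B)$. We first prove an estimate on average and then iterate it.

\begin{lemma}[tree average]\label{average}
Let $(x_i,J_i)\in\fT(B)$ be finitely many pairs such that the balls
$B_i:=B_{x_i,\min J_i}$ are disjoint. Then
\[
  \sum_i\mu(B_i)|H_{J_i}f_\theta(x_i)|\le A^{17}\lambda\mu(B).
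\]
\end{lemma}

\begin{proof}
For suitable unimodular numbers $\epsilon_i$, the left-hand side equals
$\int uf_\theta\dmu$, where
\[
  u:=\sum_su_s,\qquad
  u_s:=\sum_{i:\,s\in J_i}\epsilon_i\mu(B_i)K_s(x_i,\cdot).
\]
The balls $B_i$ and the set $\{u\ne0\}$ are contained in $3B$. We will cut $u$
into bumps on balls where the coefficients of $f$ are at most $\lambda$.

\emph{Step 1: the size of $u$.} For an interval $J$, telescoping gives
\[
  \sum_{s\in J}\psi_s(r)
  =2\int_{1/2}^1\one_{\{t2^{\min J-3}<r<t2^{\max J-2}\}}\,\mathrm{d}t .
\]
Thus $H_{J_i}$ is an average of operators $K_{R_1,R_2}$ with
$R_1\ge2^{\min J_i-4}$ and $R_2\le2^{\max J_i}$. By \eqref{tree}, we have
$2^{\max J_i}\le R_Q(\theta,x_i)$. Hence
$|H_{J_i}g(x_i)|\le T_Q^\theta g(x)$ for all bounded measurable $g$ and all
$x\in\frac1{16}B_i$. Choose $g$ with $|g|\le\one_{3B}$ and $ug=|u|$. By
disjointness, Cauchy--Schwarz and \eqref{hyp},
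\begin{equation}\label{L1}
  \|u\|_1\le\sum_i\mu(B_i)|H_{J_i}g(x_i)|
  \le A^4\int_{3B}T_Q^\theta g\dmu\le A^4\mu(3B)\le A^6\mu(B).
\end{equation}

\emph{Step 2: the regularity of $u$.} If $s\in J_i$ and $K_s(x_i,y)\ne0$, then
$B_i\subset B(y,2^{s+1})\subset4B_{x_i,s}$. For fixed $y$ and $s$, the sum of
$\mu(B_i)/\mu(B_{x_i,s})$ over these $i$ is therefore at most $A^2$. With
Lemma~\ref{bump} we get
$|u_s(y)-u_s(y')|\le2A^7(2^{-s}\rho(y,y'))^\tau$. Since
$(1-2^{-\tau})^{-1}\le2a$, the functions $v_t:=\sum_{s\ge t}u_s$ satisfy
\begin{equation}\label{regular}
  |v_t(y)-v_t(y')|\le A^8(2^{-t}\rho(y,y'))^\tau\qquad(y,y'\in X).
\end{equation}

\emph{Step 3: Whitney balls.} For $z$ with $u(z)\ne0$, let $t(z)$ be the least
integer $t$ such that
\begin{equation}\label{whitney}
  \min J_i\le t\quad\text{and}\quad\rho(z,x_i)<2^{t-1}
  \qquad\text{for some }i.
\end{equation}
Any $s$ with $u_s(z)\ne0$ has this property, so $t(z)$ is a scale, at most that
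of $B$. Put $W(z):=B(z,2^{t(z)-3})$. If $u_s(y)\ne0$ for some $y\in W(z)$ and
$s<t(z)$, then \eqref{whitney} holds with $t=t(z)-1$, which is impossible.
Hence
\begin{equation}\label{local}
  u=v_{t(z)}\quad\text{on }W(z).
\end{equation}
For the index $i$ in \eqref{whitney} we have
$W(z)\subset B_{x_i,t(z)}\subset16W(z)$, and \eqref{tree} gives
$c(x_i,t(z),\theta)\le\lambda$. So every $\varphi$ that vanishes outside $W(z)$
satisfies
\begin{equation}\label{test}
  \Big|\int f_\theta\,\varphi\dmu\Big|
  \le A^6\lambda\,\mu(\tfrac14W(z))\,\|\varphi\|_{t(z)}.
\end{equation}

\emph{Step 4: a partition of unity.} Apply Lemma~\ref{greedy} to the balls
$\frac14W(z)$. We obtain finitely many balls $W_j=W(z_j)$ such that the
$\frac14W_j$ are disjoint and the $\frac12W_j$ cover $\{u\ne0\}$. Order them so
that $t_j:=t(z_j)$ is non-increasing, and define
\[
  \Phi_0:=0,\qquad
  \Phi_j(y):=\max_{i\le j}\chi(2^{3-t_i}\rho(y,z_i)),\qquad
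  \eta_j:=\Phi_j-\Phi_{j-1}.
\]
Then $0\le\eta_j\le\one_{W_j}$ and $\sum_j\eta_j=1$ on $\{u\ne0\}$. By the
ordering, $\eta_j$ has Lipschitz constant at most $2^{5-t_j}$, and therefore
$|\eta_j(y)-\eta_j(y')|\le3(2^{-t_j}\rho(y,y'))^\tau$. By \eqref{local} we have
$u\eta_j=v_{t_j}\eta_j$. So \eqref{regular} and the product rule give, for
every $z\in W_j$,
\[
  \|u\eta_j\|_{t_j}\le4\sup_{W_j}|u|+A^8\le5(|u(z)|+A^8).
\]
We average this over $z\in\frac14W_j$ and insert it into \eqref{test}. The
balls $\frac14W_j$ are disjoint subsets of $4B$, so with \eqref{L1} we conclude
\[
  \Big|\int uf_\theta\dmu\Big|
  \le5A^6\lambda\sum_j\int_{\frac14W_j}(|u|+A^8)\dmu
  \le5A^6(A^6+A^{10})\lambda\mu(B)\le A^{17}\lambda\mu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{treeprop}]
We use induction on $n$, for all balls $B$ at once. The case $n=0$ holds
because $E_0(B)\subset2B$.

Call $(x,J)\in\fT(B)$ large if $|H_Jf_\theta(x)|>2A^{17}\lambda$. Apply
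Lemma~\ref{greedy} to the balls $B_{x,\min J}$ of all large pairs. By
Lemma~\ref{average}, the chosen balls $B_i$ satisfy
$\sum_i\mu(B_i)\le\frac12\mu(B)$. It therefore suffices to show that
\[
  E_{n+1}(B)\subset\bigcup_iE_n(B_i).
\]
Let $(x,J)\in\fT(B)$ with $|H_Jf_\theta(x)|>(n+1)A^{18}\lambda$. This pair is
large. Let $J'\subset J$ be the shortest interval containing $\max J$ for which
$(x,J')$ is large. By minimality and \eqref{single},
\[
  |H_{J'}f_\theta(x)|\le(2A^{17}+A^5)\lambda\le A^{18}\lambda .
\]
Hence $|H_{J\setminus J'}f_\theta(x)|>nA^{18}\lambda$, and in particular
$J\setminus J'$ is an interval. By Lemma~\ref{greedy}, we have $x\in2B_i$ for
some $B_i$ of scale at least $\min J'$. Then $(x,J\setminus J')\in\fT(B_i)$,
and so $x\in E_n(B_i)$.
\end{proof}

\section{Proof of the Classical Carleson Theorem}\label{sec-classical}

We use the following standard fact \cite[Chapter~I, Theorem~1 and Chapter~II,
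Theorem~4]{Stein}. The Hardy--Littlewood maximal operator $\mathcal M$ and the
maximal Hilbert transform
\[
  \mathcal H_*g:=\sup_{R>0}|\mathcal H_Rg|,\qquad
  \mathcal H_Rg(x):=\int_{|x-y|>R}\frac{g(y)}{x-y}\,\mathrm{d}y,
\]
are bounded on $L^2(\R)$. Below, $C$ denotes constants depending at most on
$p$.

\begin{proof}[Proof of Theorem~\ref{classical}]
Let $X=\R$ with Lebesgue measure and $a=4$. Let $\Theta$ consist of the
functions $\theta_n(y)=ny$ with $n\in\Z$, and put
$d_{B(x,R)}(\theta_n,\theta_{n'}):=2R|n-n'|$. Conditions
\eqref{doubling}--\eqref{growth} are clear. The trivial bound and one
integration by parts estimate the integral in \eqref{cancel} by
$\mu(B)\|\varphi\|_{\Lip(B)}\min\{1,2/d_B(\vartheta,\theta)\}$, which implies
\eqref{cancel}.

Let $K(x,y):=\gamma/(x-y)$ for $x\ne y$, with a constant $0<\gamma\le1$. This
kernel satisfies \eqref{kernel}. If $|x-x'|<R$, then the kernels of
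$\mathcal H_R$ at $x$ and at $x'$ differ by at most $CR/(R^2+|x-y|^2)$. Hence
$T_*g\le C\gamma(\mathcal H_*g+\mathcal Mg)$. We fix $\gamma$ so small that the
hypothesis of Theorem~\ref{metric} holds.

Uniformly in $N$ and $0<|t|<\pi$, the Dirichlet kernel satisfies
\[
  \frac{\sin((N+\frac12)t)}{\sin(t/2)}=\frac{e^{iNt}-e^{-iNt}}{it}+O(1).
\]
With $I:=[-\pi,3\pi]$, it follows that
\[
  \sup_N|S_Nf(x)|\le C\,T(f\one_I)(x)+C\|f\|_{L^1(0,2\pi)}
  \qquad(0\le x\le2\pi).
\]
Suppose $\|f\|_{L^p(0,2\pi)}=1$. Split $I$ into the set $F_0$ where $|f|\le1$
and the sets $F_k$, $k\ge1$, where $2^{k-1}<|f|\le2^k$. Then
$\mu(F_k)\le C2^{-kp}$. We apply Theorem~\ref{metric} with $q=(1+p)/2$ and
$G=[0,2\pi]$ to each function $2^{-k}f\one_{F_k}$. The series
$\sum_k2^{k-kp/q}$ converges, so by homogeneity we obtain for all $f$
\[
  \int_0^{2\pi}\sup_N|S_Nf(x)|\,\mathrm{d}x\le C\|f\|_{L^p(0,2\pi)}.
\]
A trigonometric polynomial $P$ satisfies $S_NP=P$ for large $N$. Therefore
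\[
  \int_0^{2\pi}\limsup_{N\to\infty}|S_Nf(x)-f(x)|\,\mathrm{d}x
  \le C\|f-P\|_{L^p(0,2\pi)}.
\]
Since trigonometric polynomials are dense, the left-hand side is zero.
\end{proof}

\end{document}
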